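\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator*{\Res}{Res}

\title[KP tau functions of finite type]{Every KP tau function of finite type comes from topological recursion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

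\begin{abstract}
We prove a converse to the KP integrability of topological recursion on rational curves. A solution of the KP hierarchy is produced by the recursion if and only if its genus expansion has the Dubrovin--Zhang form in finitely many fields. The spectral curve is reconstructed from the solution. As applications we classify the finite-component reductions of the hierarchy, prove the Ferapontov--Moro conjecture for KP, and show that KP integrable cohomological field theories are generically semisimple and satisfy the recursion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Topological recursion (TR)~\cite{EO} builds a system of symmetric differentials $\omega^{(g)}_n$ from a curve with two functions $x,y$ and a bidifferential $B$. Alexandrov, Bychkov, Dunin-Barkowski, Kazarian and Shadrin proved in~\cite{ABDKS} that on a rational curve these differentials always expand into a KP tau function, even if $x$ and $y$ are only germs at the zeros of $dx$. They note that the resulting family of tau functions is large, and they do not describe it.

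The goal of this paper is to characterize that family by a condition on the tau function alone. The condition mentions no curve, no analytic continuation and no loop equations, and it does not assume semisimplicity. The proof also locates TR inside the KP hierarchy: the germs $x$ parametrize the reductions to finitely many fields, and the germs $y$ parametrize their generic solutions up to translation.

\subsection{Main theorems}\label{sec:main}

Let $R=\C[[t_1,t_2,\dots]]$, $\p_k=\p/\p t_k$ and $\p=\p_1$. For $G\in R$ put
\[
\omega_n[G]=d_1\cdots d_n\,D(z_1)\cdots D(z_n)G\big|_{t=0},\qquad D(z)=\sum_{k\ge1}\frac{z^{-k}}{k}\p_k .
\]
A series $F\in R[[\hbar]]$ is a \emph{KP solution} if $\exp(\hbar^{-2}F(\hbar t))$ is a KP tau function. Write $F_0=F|_{\hbar=0}$. We call $F$ \emph{normalized} if $F_0$ has no terms of degree at most two; a change of local coordinate reduces everything to this case, see Section~\ref{sec:background}. The \emph{rank} of $F$ is the rank of the matrix $\p_a\p_b\p_cF_0(0)$ with rows $a$ and columns $(b,c)$.

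By \emph{rational spectral curve data} we mean:
\begin{itemize}
\item the curve $\C P^1$ with $B=dz_1dz_2/(z_1-z_2)^2$, and finitely many distinct points $q_i\in\C$;
\item series $x_i\in\C[[z-q_i]]$ with a zero of order $r_i\ge2$ at $q_i$;
\item series $y_i\in\C[[z-q_i]]$ with $y_i'(q_i)\ne0$.
\end{itemize}
We regard $x$ and $y$ as elements of $\cO=\bigoplus_i\C[[z-q_i]]$ and set $N=\sum_i(r_i-1)$. If some $r_i>2$, TR means the recursion of Bouchard and Eynard~\cite{BE}. The potential $F^{x,y}=\sum_g\hbar^{2g}F_g^{x,y}$ is defined by $\omega_n[F^{x,y}_g]=\omega^{(g)}_n$ for $n\ge1$, $2g-2+n>0$, where the right side is expanded at infinity. Its other Taylor coefficients are zero.

\begin{definition}\label{def:finite}
A normalized series $F=\sum_{g\ge0}\hbar^{2g}F_g$ is of \emph{finite type} if, for some $N\ge1$ and some $v^1,\dots,v^N\in R$ without constant terms,
\begin{enumerate}[(a)]
\item $F$ has rank $N$;
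\item every $\p_a\p_bF_0$ is a formal power series in $v^1,\dots,v^N$;
\item every $F_g$, $g\ge1$, is a formal power series in finitely many of the jets $\bar v^\alpha_m=\p^mv^\alpha-\p^mv^\alpha(0)$, $m\ge0$.
\end{enumerate}
\end{definition}

This is the shape of the genus expansion in the theory of Dubrovin and Zhang~\cite{DZ}.

\begin{theorem}\label{th:main}
A normalized series $F=\sum_g\hbar^{2g}F_g$ is a KP solution of finite type if and only if, up to constant terms, $F=F^{x,y}$ for some rational spectral curve data. The rank of $F$ is then $\sum_i(r_i-1)$. The series $F$ determines the points $q_i$, each $x_i$ up to reparametrization $x_i\mapsto\varphi_i(x_i)$, and each $y_i\,dx_i$ up to the differential of a series in $x_i$.
\end{theorem}

The second theorem needs no assumption on jets. Let $R_x$ be the set of $G\in R$ such that every $\omega_n[G]$, $n\ge1$, is rational, has poles only at $z_j=q_i$, and satisfies the \emph{linear loop equations}
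\[
\Res_{z_1=q_i}x_i(z_1)^k\,\omega_n[G]=0\qquad\text{for all $i$ and all $k\ge0$.}
\]
For $f\in\cO$ define an operator $\p_f$ on $R_x$ by
\[
\omega_n[\p_fG]=-\sum_i\Res_{z=q_i}f(z)\,\omega_{n+1}[G](z,\cdot),\qquad n\ge0.
\]
Since $\p_{z^k}=\p_k$, these operators complete the KP flows.

\begin{theorem}\label{th:loop}
Fix $x$, and let $F\in R[[\hbar]]$ be a normalized KP solution of rank $N=\sum_i(r_i-1)$. Up to terms affine in $t$, the following are equivalent:
\begin{enumerate}[(i)]
\item $F\in R_x[[\hbar]]$;
\item $F$ solves the reduction $U^x$ of Section~\ref{sec:GD}, which requires the symbol of $x_i(L)$ to have no pole at $q_i$, where $L$ is the Lax operator;
\item $F=e^{\p_f}F^{x,y}$ for some $y$ and some $f\in\hbar\,\cO[[\hbar]]$.
\end{enumerate}
\end{theorem}

In particular, KP and the linear loop equations force the quadratic and higher loop equations, after a translation of the times of order $\hbar$.

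\subsection{Background}\label{sec:background}

We use the following standard facts on KP, see~\cite{TT,NZ}. Put $\Delta(z)=(e^{\hbar D(z)}-1)/\hbar$. A series $F$ is a KP solution if and only if
\begin{equation}\label{eq:Fay}
e^{\Delta(z_1)\Delta(z_2)F}=1-\frac{(\Delta(z_1)-\Delta(z_2))\p F}{z_1-z_2}.
\end{equation}
Equivalently, $\p_a\p_bF=P_{ab}[u]$, where $u_k=\p\p_kF$ and the $P_{ab}$ are universal polynomials in the $(\hbar\p)^mu_k$ without constant term. The restrictions of the $u_k$ to the \emph{axis} $t=(s,0,0,\dots)$ can be prescribed arbitrarily, and they determine $F$ up to affine terms. The Lax symbol $L=p+O(p^{-1})$ is defined by $\res L^k=u_k$ and satisfies
\begin{equation}\label{eq:Lax}
\hbar\p_kL=[(L^k)_+,L],\qquad\text{for the product}\quad a\circ b=\sum_{j\ge0}\frac1{j!}\,\p_p^ja\cdot(\hbar\p)^jb .
\end{equation}

Setting $\hbar=0$ gives the dispersionless hierarchy (dKP). The series $z=\lambda(p)=L|_{\hbar=0}$ is inverse to $p(z)=z-D(z)\p F_0$, and $\p_k\lambda=B_k'\,\p\lambda-\lambda'\,\p B_k$ with $B_k=(\lambda^k)_+$. Put $X_k=-\p_k\lambda/\lambda'$ and $X=X_1$. Since $X_k=O(p^{-1})$, we get
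\begin{equation}\label{eq:X}
X_k=(B_k'X)_-,\qquad \p_k\,p(z)=X_k(p(z)).
\end{equation}
With $p_j=p(z_j)$, the linearization of dKP at $F_0$ is
\begin{equation}\label{eq:lin}
D(z_1)D(z_2)G+\frac{(D(z_1)-D(z_2))\p G}{p_1-p_2}=0 .
\end{equation}

A change of local coordinate preserves KP~\cite[Theorem 2.3]{ABDKSxy}. By~\eqref{eq:Fay} at $\hbar=0$, replacing $z$ by $p(z)|_{t=0}$ removes the quadratic part of $F_0$. It acts on the times by a triangular linear map that preserves $\p$. So normalization loses no generality.

About TR we use four facts. Let $\Phi\in\cO$ satisfy $d\Phi=y\,dx$, and let $E=\sum_kt_k\p_k$.
\begin{itemize}
\item[(T1)] $F^{x,y}$ is a KP solution.
\item[(T2)] $F_g^{x,y}\in R_x$.
\item[(T3)] $(E-\p_\Phi)F_g^{x,y}=(2-2g)F_g^{x,y}+\mathrm{const}$ (the dilaton equation).
\item[(T4)] $\p_{f_1}\p_{f_2}\p_{f_3}F_0^{x,y}(0)=\sum_i\Res_{q_i}df_1\,df_2\,df_3/(dx\,dy)$.
\end{itemize}
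For simple zeros of $dx$, (T1) is the theorem of~\cite{ABDKS}, and (T2)--(T4) are in~\cite{EO}, up to the convention for the sign of $y$. In general, each $\omega^{(g)}_n$ depends on finite jets of $x,y$ and is the limit of the differentials obtained by splitting the zeros of $dx$, see~\cite{BBCKS} and~\cite[Section 5]{ABDKSdeg}. All four facts pass to this limit once the residues are written as integrals over fixed circles.

Earlier passages from integrability to TR start from a given structure. Examples are rational differential systems of topological type~\cite{BBE,BEM} and hypergeometric tau functions~\cite{BDKS}. The extensions~\cite{ABDKSdeg,ABDKSnp,ABDKSblob} of~\cite{ABDKS} go from TR to KP. So does~\cite{GJZ}, which relates a global function $x$ to a reduction of KP. For $x=z^2$, the implication (ii)$\Rightarrow$(iii) is a form of the quasitriviality of KdV~\cite{DZ}.

Several ideas below have known ancestors. Condition~(ii) localizes the Gelfand--Dickey reductions and Krichever's rational reductions~\cite{Kri}, and regularity conditions on functions of $L$ also appear in~\cite{TT}. The Loewner equation for reductions of dKP is due to Gibbons and Tsarev~\cite{GT}, and the hodograph method to Tsarev~\cite{Ts}. Kontsevich and Soibelman~\cite{KS} treat $x$ as a foliation of a symplectic surface.

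\subsection{Applications}

Let $\cA$ be the ring of formal power series in the variables $(\hbar\p)^mw^\alpha$, $1\le\alpha\le N$, $m\ge0$. Its elements are the series $\sum_d\hbar^dA_d$ in which $A_d$ is a differential polynomial of degree $d$ with coefficients in $\C[[w]]$.

\begin{definition}\label{def:red}
An \emph{$N$-component reduction} of KP is a sequence $U_k\in\cA$ without constant terms, with $U_k=w^k$ for $k\le N$, such that the KP flows preserve the constraints $u_k=U_k[u_1,\dots,u_N]$. Explicitly, let $d_a$ be the continuous derivation of $\cA$ that commutes with $\hbar\p$ and satisfies $d_aU_k=\hbar\p P_{ak}[U]$ for $k\le N$. We require this equation for all $a$ and $k$. A \emph{hydrodynamic reduction} is defined in the same way for dKP, with $U_k\in\C[[w]]$.
\end{definition}

The constraints propagate from the axis. Hence any $w(s)\in\C[[s,\hbar]]^N$ without constant term is the restriction of $(u_1,\dots,u_N)$ for a normalized solution of the reduction, unique up to affine terms.

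\begin{theorem}\label{th:red}
Every hydrodynamic reduction is the limit at $\hbar=0$ of exactly one reduction of KP, and that reduction is $U^x$ for some $x$. Consequently, every normalized rank $N$ solution of any $N$-component reduction is a translate $e^{\p_f}F^{x,y}$ of a TR potential, up to affine terms.
\end{theorem}

Ferapontov and Moro~\cite{FM} conjectured that the hydrodynamic reductions of the dispersionless limit of a $(2+1)$-dimensional soliton equation deform into reductions of the equation itself. This property is the basis of the classification method of~\cite{FMN}. For KP they computed the deformation through order $\hbar^6$ for one component and through order $\hbar^2$ for two. Theorem~\ref{th:red} proves the conjecture for KP, to all orders and for any number of components; see Remark~\ref{rem:FM}. We do not treat other soliton equations.

The second application concerns cohomological field theories (CohFTs) that become KP tau functions after a linear change of variables, as in~\cite{Kaz,Al,Kra}.

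\begin{corollary}\label{cor:CohFT}
Let $\cF(T)=\sum_g\hbar^{2g}\cF_g(T)$, $T\in V[[\psi]]$, be the potential of a CohFT with flat unit on a finite-dimensional vector space $V$. Let $A_k\in V[[\psi]]$ be such that the vectors $A_k(0)$ span $V$. Suppose that $\cF(\sum_kt_kA_k)$ becomes a KP solution after a quadratic form is added in genus zero. Then the normalized solution is a TR potential $F^{x,y}$, up to constants, and the Frobenius manifold of the CohFT is generically semisimple.
\end{corollary}

\subsection{Organization of the paper}

Section~\ref{sec:loop} proves a uniqueness lemma for KP solutions in $R_x$. Section~\ref{sec:GD} constructs the reductions $U^x$. In Section~\ref{sec:curve} we recover $x$ and $y$ from $F_0$, and Section~\ref{sec:proof} proves the main theorems. Sections~\ref{sec:red} and~\ref{sec:CohFT} contain the applications. Appendix~\ref{sec:conv} shows that analytic reductions have analytic deformations.

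\subsection{Notation}
\begin{itemize}
\item A prime is the derivative in $p$ or $z$.
\item For a Laurent series at infinity, $\res$ is the coefficient of $p^{-1}$, and $(\cdot)_+$, $(\cdot)_-$ are the polynomial part and the rest.
\item $\cP$ is the space of rational functions that vanish at infinity and have poles only at the $q_i$.
\item For a collection of Laurent series at the $q_i$, $(\cdot)_-\in\cP$ is the sum of the principal parts. On $\C[p]\oplus\cP$ the two meanings of $(\cdot)_-$ agree, and $\res a=\sum_i\Res_{q_i}a\,dp$.
\item $Q_0=\prod_i(p-q_i)^{r_i-1}$.
\end{itemize}

\section{Linear loop equations}\label{sec:loop}

Pair $f\in\cO$ with $W\in\cP$ by $\langle f,W\rangle=\sum_i\Res_{q_i}W\,df$. Let $\cO^x=\bigoplus_i\C[[x_i]]$, and let $\Xi\subset\cP$ be its annihilator. Then $\cO/\cO^x$ is the full dual space of $\Xi$. Pairing with $x_i^k$ shows that the pole order at $q_i$ of an element of $\Xi$ is never a positive multiple of $r_i$.

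By definition, $G\in R_x$ if and only if $D(z_1)\cdots D(z_n)G|_{t=0}\in\Xi^{\otimes n}$ for all $n$. Equivalently, each multilinear form $\p_{f_1}\cdots\p_{f_n}G(0)$ on $\C[z]$ depends only on finite jets of the $f_j$ at the $q_i$, and its extension to $\cO$ vanishes for $f_1\in\cO^x$. Thus $R_x=\prod_n\operatorname{Sym}^n\Xi$ is a subring of $R$, closed under substitution into power series. The operators $\p_fG=\langle f,D(z)G\rangle$ are commuting derivations of it.

\begin{lemma}\label{lem:rigid}
If two normalized KP solutions in $R_x[[\hbar]]$ have the same $u_1,\dots,u_N$ on the axis, then they differ by affine terms. The same holds for dKP. If $G\in R_x$ solves~\eqref{eq:lin} at a normalized $F_0$, and $\p\p_kG=0$ on the axis for $k\le N$, then $G$ is affine.
\end{lemma}

\begin{proof}
Suppose not. Take the first coefficient in $\hbar$ of the difference that is not affine, or take $G$ in the last case. Let $H$ be its lowest nonzero homogeneous part of degree $n\ge2$. The second derivatives of $F_0$ vanish at the origin, so the terms of degree $n-2$ in~\eqref{eq:Fay} or~\eqref{eq:lin} give
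\[
D(z_1)D(z_2)H=-\frac{(D(z_1)-D(z_2))\p H}{z_1-z_2},\qquad\text{that is,}\qquad \frac{\p_a\p_bH}{ab}=\frac{\p\,\p_{a+b-1}H}{a+b-1}.
\]
Hence $\p_{f_1}\cdots\p_{f_n}H=\theta(f_1'\cdots f_n')$, where $\theta(f')=\p_f\p^{n-1}H$. By continuity this holds for all $f_j\in\cO$. Taking $f_1=x$, an arbitrary $f_2$, and $f_3=\dots=f_n=z$ shows that $\theta$ vanishes on $x'\cO$. By assumption it also vanishes on $1,z,\dots,z^{N-1}$, which span $\cO/x'\cO=\C[z]/(Q_0)$. So $H=0$, a contradiction.
\end{proof}

\section{Local Gelfand--Dickey reductions}\label{sec:GD}

Give $(\hbar\p)^mw^\alpha$ the weight $m+1$. Then $\cA=\prod_m\cA_m$, where the space $\cA_m$ of weight $m$ is finite-dimensional. For a ring $K$ of functions or series in $p$, the space $K_\cA=\prod_mK\otimes\cA_m$ is an algebra under the product~\eqref{eq:Lax}. Expansion of rational symbols at infinity or at $q_i$ is a homomorphism. We call the elements of the subalgebra $\C[[p-q_i]]_\cA\subset\C((p-q_i))_\cA$ \emph{regular} at $q_i$.

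Let $L=p+\ell$, where $\ell=\sum_{m\ge1}\ell_m$ and $\ell_m\in\cP\otimes\cA_m$. For a polynomial $f$, let $T_mf$ be the weight $m$ part of $f(L)$. Then $T_0f=f(p)$, and the identity $(zf)(L)=L\circ f(L)$ gives
\[
T_m(zf)-p\,T_mf=\hbar\p\,T_{m-1}f+\sum_{j<m}(\ell\circ T_jf)_m .
\]
By induction, $T_m$ is a differential operator of order at most $m$, whose coefficients are rational with finite poles only at the $q_i$. Therefore $f\mapsto f(L)$ extends by continuity to a homomorphism $\C[[z-q_i]]\to\C((p-q_i))_\cA$. Since $\hbar\p$ raises the weight,
\begin{equation}\label{eq:triang}
T_mf=f'(p)\,\ell_m+(\text{terms that involve only }\ell_1,\dots,\ell_{m-1}),\qquad m\ge1 .
\end{equation}

\begin{proposition}\label{prop:GD}
There is a unique such $L$ for which
\begin{equation}\label{eq:GD}
x_i(L)\text{ is regular at }q_i\text{ for all }i,\qquad \res L^k=w^k\text{ for }k\le N.
\end{equation}
The sequence $U^x_k=\res L^k$ is an $N$-component reduction of KP.
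\end{proposition}

\begin{proof}
The map $Y\mapsto(x'Y)_-$ on $\cP$ is onto. Its kernel consists of the fractions $P/Q_0$ with $\deg P<N$. The first $N$ coefficients at infinity are coordinates on this kernel. So the map
\begin{equation}\label{eq:bij}
\cP\to\cP\oplus\C^N,\qquad Y\mapsto\bigl((x'Y)_-,\ (\res p^{k-1}Y)_{k\le N}\bigr)
\end{equation}
is bijective. By~\eqref{eq:triang}, conditions~\eqref{eq:GD} now determine the $\ell_m$ one after another.

Define the derivation $d_a$ by $d_aw^k=\res[(L^a)_+,L^k]$ for $k\le N$. By~\eqref{eq:Lax} it is the derivation of Definition~\ref{def:red}, and it suffices to show that
\[
Z=d_aL-[(L^a)_+,L]=d_aL+[(L^a)_-,L]\in\cP_\cA
\]
vanishes. The variation of $x_i(L)$ in the direction $Z$ is $d_a(x_i(L))-[(L^a)_+,x_i(L)]$. It is regular at $q_i$, because $(L^a)_+$ is a polynomial in $p$. The variation of $\res L^k$ is zero for $k\le N$. By~\eqref{eq:triang}, the part of $Z$ of lowest weight lies in the kernel of~\eqref{eq:bij}. So $Z=0$.
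\end{proof}

\begin{remark}
For $x=z^r$, condition~\eqref{eq:GD} says that $L^r$ is a differential operator. For $x=z^2+cz^3$ and the single point $q=0$, the coefficients of $w^2$ and $\hbar^2\p^2w$ in $U_2^x$ are $-3c/2$ and $-c/4$. This agrees with the relation $b_1=\mu'/12$ of~\cite[Section 2.1]{FM}.
\end{remark}

\begin{proposition}\label{prop:equiv}
A normalized KP solution solves $U^x$ if and only if it lies in $R_x[[\hbar]]$ up to affine terms. A normalized dKP solution solves $U^x|_{\hbar=0}$ if and only if it lies in $R_x$.
\end{proposition}

\begin{proof}
For a polynomial $f=\sum f_az^a$ put $d_f=\sum_{a\ge1}f_ad_a$. Then $d_fL=-[f(L)_-,L]$. Each weight component of $f(L)_-$ depends only on finite jets of $f$ at the $q_i$. So $d_f$ is defined for all $f\in\cO$. It raises the weight. By~\eqref{eq:GD}, it vanishes for $f\in\cO^x$.

Put $\Omega(f,h)=\sum f_ah_bP_{ab}[U^x]$. Then $\hbar\p\,\Omega(f,h)=d_f\res h(L)$. The operator $\hbar\p$ is injective in positive weight, and $\Omega$ has no constant term. Hence each weight component of $\Omega(f,h)$ depends on finite jets of $f,h$ at the $q_i$ and vanishes for $f\in\cO^x$.

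For a solution $F$ of $U^x$ and $n\ge2$ we have
\[
\hbar^{n-2}\p_{f_1}\cdots\p_{f_n}F=\bigl(d_{f_3}\cdots d_{f_n}\Omega(f_1,f_2)\bigr)\big|_{w=(u_1,\dots,u_N)} .
\]
Since $u_k(0)=O(\hbar)$, an element of weight $m$ evaluates at $t=0$ to $O(\hbar^{m/2})$. So each power of $\hbar$ involves finitely many weights, and the terms of $F$ of degree $n\ge2$ lie in $R_x[[\hbar]]$.

Conversely, let $F\in R_x[[\hbar]]$. Take the solution of $U^x$ with the same $u_1,\dots,u_N$ on the axis, and apply Lemma~\ref{lem:rigid}. The statement for dKP follows in the same way, because every solution of $U^x|_{\hbar=0}$ is the leading term of the solution of $U^x$ with the same data on the axis.
\end{proof}

\section{Reconstruction of the spectral curve}\label{sec:curve}

\subsection{The function \texorpdfstring{$x$}{x}}

Let $F_0$ be a normalized dKP solution. Its second derivatives and $\lambda$ determine each other, so its rank is the dimension of the span of the $X_k|_{t=0}$. By~\eqref{eq:X}, $X_k=(kp^{k-1}X)_-$ at $t=0$. This span is therefore the $\C[p]$-module generated by $X|_{t=0}$ in $\C((p^{-1}))/\C[p]$. Thus the rank is $N$ exactly when $X|_{t=0}$ is a reduced fraction with denominator of degree $N$. In this case $X_1,\dots,X_N$ at $t=0$ form a basis of the proper fractions with that denominator. It follows that the matrix
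\begin{equation}\label{eq:Jac}
\p_a\p_k\p F_0(0)=-\res\bigl(kp^{k-1}X_a\bigr)\big|_{t=0},\qquad a,k\le N,
\end{equation}
is invertible.

\begin{proposition}\label{prop:x}
Let $F_0$ be a normalized dKP solution that satisfies (a) and (b) of Definition~\ref{def:finite}. Then $F_0\in R_x$ for some $x$ with $\sum_i(r_i-1)=N$. An invertible change of the variables $v$ makes $v^k=\p\p_kF_0$.
\end{proposition}

\begin{proof}
By (b), the functions $\p\p_kF_0$ factor through $v$. Since~\eqref{eq:Jac} is invertible, the last statement follows, and the matrix $(\p_kv^\alpha)_{k,\alpha\le N}$ is invertible over $R$. Now $X_k=-\sum_\alpha\p_kv^\alpha\cdot\p_{v^\alpha}\lambda/\lambda'$. So $X_{N+1}$ is an $R$-linear combination of $X_1,\dots,X_N$. By~\eqref{eq:X}, $X=P/Q$ with $P,Q\in R[p]$ and $Q$ monic of degree $N$. At $t=0$ this fraction is reduced. Define $q_i$ and $r_i$ by $Q|_{t=0}=\prod_i(p-q_i)^{r_i-1}$.

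On the axis, $\lambda$ satisfies the Loewner equation
\[
\p_s\lambda+\frac{P(p,s)}{Q(p,s)}\,\p_p\lambda=0,\qquad\lambda(p,0)=p .
\]
Hence $\lambda\in p+s\,\cP[[s]]$. Since $P(q_i,0)\neq0$, there is a unique first integral $I_i\in\C[[p-q_i,s]]$ with
\[
Q\,\p_sI_i+P\,\p_pI_i=0,\qquad I_i(q_i,s)=s .
\]
Define
\begin{equation}\label{eq:defx}
x_i(z)=I_i(z,0).
\end{equation}
Then $x_i(q_i)=0$, and $x_i'=-(Q\,\p_sI_i/P)|_{s=0}$ has a zero of order $r_i-1$.

In $\C((p-q_i))[[s]]$, both $x_i(\lambda)$ and $I_i$ are killed by $\p_s+X\p_p$, and they agree at $s=0$. So they are equal, and $x_i(\lambda)$ is regular at $q_i$. Compare $\lambda$ with the symbol of Proposition~\ref{prop:GD} at $\hbar=0$, $w=v(s)$. The lowest term in $s$ of their difference lies in the kernel of~\eqref{eq:bij}, so they coincide. Thus $F_0$ satisfies the constraints $U^x|_{\hbar=0}$ on the axis, and hence everywhere. Proposition~\ref{prop:equiv} gives $F_0\in R_x$.
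\end{proof}

\subsection{Jet coordinates}\label{sec:jets}

For the rest of this section, $F_0\in R_x$ is a normalized dKP solution of rank $N=\sum_i(r_i-1)$, and $v^k=\p\p_kF_0$ for $k\le N$. By Proposition~\ref{prop:equiv}, $\lambda=\lambda(p,v)\in p+\cP[[v]]$ and
\[
I_i=x_i(\lambda)\in\C[[p-q_i,v]].
\]
Let $Q\in\C[[v]][p]$ be the product of the Weierstrass polynomials of the $I_i'$. It is monic of degree $N$, it equals $Q_0$ at $v=0$, and $I_i'/Q$ is a unit at $q_i$. Put
\[
\cM_n=\{P/Q^n : P\in R[p],\ \deg P<nN\},\qquad \cM=\bigcup_n\cM_n .
\]
We identify series in $z^{-1}$ with series in $p^{-1}$ by $z=\lambda(p)$. Residues at $q_i$ are taken after expansion in $t$.

The series $Y_\alpha=-\p_{v^\alpha}\lambda/\lambda'$ lie in $\cM_1$, because $I_i'Y_\alpha=-\p_{v^\alpha}I_i$ is regular. So all $X_k$ lie in $\cM_1$. At $t=0$, both $(Y_\alpha)$ and $(X_k)_{k\le N}$ are bases of the proper fractions with denominator $Q_0$, and $X$ has a pole of order exactly $r_i-1$ at $q_i$.

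The derivative $\p_a$ at fixed $z$ acts as $\p_a+X_a\p_p$ in the variable $p$. It maps $\cM_n$ to $\cM_{n+2}$. Hence
\begin{equation}\label{eq:e}
e_{k,m}:=D(z)\p^mv^k=-(\p+X\p_p)^mX_k\in\cM_{2m+1}.
\end{equation}
For $G\in R_x$, the series $D(z)G$ lies in $\cP[[t]]$ in either variable. The substitution $z=\lambda(p)$ preserves residues, so
\begin{equation}\label{eq:moving}
\Res_{p=q_i}\bigl(D(z)G\bigr)\,I_i^k\,I_i'\,dp=0,\qquad k\ge0 .
\end{equation}

\begin{lemma}\label{lem:jets}
The functions $e_{k,m}|_{t=0}$, $k\le N$, $m\ge0$, form a basis of $\Xi$. Consequently, $R_x$ is the completion by degree of the polynomial ring in the independent variables $\bar v^k_m$.
\end{lemma}

\begin{proof}
These functions lie in $\Xi$ because $\p^mv^k\in R_x$. Let $\Xi_m\subset\Xi$ consist of the functions whose pole order at each $q_i$ is less than $(m+1)r_i$, and put $\Xi_{-1}=0$. Since positive multiples of $r_i$ do not occur as pole orders, $\dim\Xi_m/\Xi_{m-1}\le N$.

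Restrict to the axis and expand at $q_i$, with $\deg(p-q_i)=1$ and $\deg s=r_i$. The lowest term of $Q$ is a multiple of $(p-q_i)^{r_i-1}$. The lowest part of $\p+X\p_p$ is $\p_s+c\,(p-q_i)^{1-r_i}\p_p$ with $c\ne0$, and it has degree $-r_i$.

Let $Y$ be a constant linear combination of $X_1,\dots,X_N$. Suppose that $Y|_{s=0}$ has a pole of order $j$ at $q_i$, where $1\le j<r_i$. Then the lowest term of $Y$ is a multiple of $(p-q_i)^{-j}$, and $(\p+X\p_p)^mY|_{s=0}$ has a pole of order exactly $j+mr_i$. If $Y|_{s=0}$ is regular at $q_i$, then all terms of $Y$ have nonnegative degree, and this pole has order at most $mr_i$. A nonzero $Y$ has a pole at some $q_i$. So $e_{1,m},\dots,e_{N,m}$ at $t=0$ lie in $\Xi_m$ and are independent modulo $\Xi_{m-1}$.

The second statement follows because the $e_{k,m}|_{t=0}$ are the linear parts of the $\bar v^k_m$.
\end{proof}

\begin{lemma}\label{lem:flows}
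If $G\in R_x$ solves~\eqref{eq:lin}, then $G-\p_fF_0$ is affine for some $f\in\cO$, unique modulo $\cO^x$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:jets}, there is a unique $f\in\cO/\cO^x$ with $\p_f\p^mv^k(0)=\p^{m+1}\p_kG(0)$ for all $m$ and all $k\le N$. The series $\p_fF_0$ solves~\eqref{eq:lin}, since $\p_f$ is a derivation that commutes with the $\p_k$. Apply Lemma~\ref{lem:rigid} to $G-\p_fF_0$.
\end{proof}

\begin{lemma}\label{lem:poles}
If $G\in R_x$ and $D(z)G\in\cM_{2j+1}$, then $G$ is a power series in the $\bar v^k_m$ with $m\le j$.
\end{lemma}

\begin{proof}
At $v=0$ the derivatives $\p_{v^\alpha}I_i=-x_i'Y_\alpha$ span $\C[[p-q_i]]/(x_i')$. So $I_i$ is a versal unfolding of $x_i$. In a suitable formal coordinate $\zeta(p,v)$ it equals $\zeta^{r_i}+\sum_{l\le r_i-2}a_l(v)\zeta^l$, where the $da_l(0)$ are independent. Over the algebraic closure of the fraction field of $\C[[v]]$, this polynomial has $r_i-1$ simple critical points with distinct critical values. If $\varphi$ is a polynomial and $(I_i')^{2j}$ divides $\varphi(I_i)$, then $\varphi$ vanishes to order at least $j$ at each critical value. Hence the powers $I_i^k$, $0\le k<j(r_i-1)$, are independent over $\C[[v]]$ modulo $Q^{2j}$.

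The residue pairing between $\cM_{2j+1}$ and regular germs at the $q_i$ modulo $Q^{2j+1}$ is perfect. Also, $\C[[v]]$ embeds in the domain $R$. So~\eqref{eq:moving} imposes at least $jN$ independent conditions on the free module $\cM_{2j+1}$ of rank $(2j+1)N$. The solutions of these conditions form a module of rank at most $(j+1)N$. It contains $D(z)G$, and it contains the $(j+1)N$ independent elements $e_{k,m}$ with $m\le j$. Hence $c\,D(z)G$ is an $R$-linear combination of these elements for some nonzero $c\in R$.

On the other hand, $D(z)G=\sum_{k,m}(\p G/\p\bar v^k_m)\,e_{k,m}$, and the orders in $t$ of the coefficients tend to infinity. Such expansions are unique, by Lemma~\ref{lem:jets} applied to the terms of lowest degree. Thus $c\,\p G/\p\bar v^k_m=0$ for $m>j$.
\end{proof}

\subsection{The function \texorpdfstring{$y$}{y}}

For $f\in\cO$ put $h(f;v)=\sum_i\Res_{q_i}f(\lambda)\,dp\in\C[[v]]$. This series depends only on $f$ and $x$. We have
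\begin{equation}\label{eq:h}
\p_f\p F_0=h(f;v(t)),
\end{equation}
by the definition of $\lambda$ for polynomial $f$, and by continuity in general.

\begin{proposition}\label{prop:y}
There is $y\in\cO$ with all $y_i'(q_i)\ne0$ such that $F_0=F_0^{x,y}$.
\end{proposition}

\begin{proof}
The series $c^{-2}F_0(ct)$ solves dKP for every $c\neq0$, so $(E-2)F_0$ solves~\eqref{eq:lin}. Lemma~\ref{lem:flows} gives $\Phi\in\cO$ with
\begin{equation}\label{eq:dil}
(E-2)F_0=\p_\Phi F_0 ,
\end{equation}
since neither side has affine terms. The terms of degree two and three give, at $t=0$,
\[
\langle\Phi,e_{k,0}\rangle=0,\qquad\langle\Phi,e_{k,1}\rangle=\langle z,e_{k,0}\rangle .
\]
The first equation shows that $x'$ divides $\Phi'$. Define $y=\Phi'/x'$.

Choose the constant combination $Y$ of $X_1,\dots,X_N$ with $Y|_{t=0}=1/(p-q_i)$, and put $W=(\p+X\p_p)Y|_{t=0}\in\Xi$. By the proof of Lemma~\ref{lem:jets}, $W$ has a pole of order $r_i+1$ at $q_i$, and of order at most $r_l$ at any other $q_l$. The second equation and the vanishing of $\Res_{q_l}W\,dx_l$ give
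\[
1=\langle\Phi,W\rangle=\sum_l\Res_{q_l}\bigl(y_l-y_l(q_l)\bigr)W\,dx_l .
\]
Only $l=i$ contributes, and its contribution is a multiple of $y_i'(q_i)$. So $y_i'(q_i)\ne0$.

Put $H(t,v)=\sum_kt_k\,h(z^k;v)-h(\Phi;v)$. Applying $\p$ to~\eqref{eq:dil} and using~\eqref{eq:h} gives $\p F_0=H(t,v(t))$. Apply $\p_a$ for $a\le N$. Since $h(z^a;v)=v^a$ and $(\p_av^\alpha)$ is invertible, we obtain the hodograph equations
\[
(\p_{v^\alpha}H)(t,v(t))=0,\qquad\alpha=1,\dots,N .
\]
One more derivative $\p_a$ at $t=0$ shows that the Hessian of $H(0,v)$ at $v=0$ is invertible. So these equations have only one solution with $v(0)=0$.

By (T1)--(T4), $F_0^{x,y}$ is also a normalized dKP solution of rank $N$ in $R_x$ that satisfies~\eqref{eq:dil}. It therefore has the same $v(t)$, and hence the same second derivatives.
\end{proof}

\section{Proof of Theorems~\ref{th:main} and~\ref{th:loop}}\label{sec:proof}

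\begin{proof}[Proof of Theorem~\ref{th:loop}]
The equivalence of (i) and (ii) is Proposition~\ref{prop:equiv}. For $f\in\hbar\,\cO[[\hbar]]$, the operator $e^{\p_f}$ is a ring automorphism of $R_x[[\hbar]]$ that commutes with the $\p_k$. So it preserves KP solutions, and (iii) implies (i).

Assume (i), and choose $y$ by Proposition~\ref{prop:y}. Suppose that $F-e^{\p_f}F^{x,y}=\hbar^dG+O(\hbar^{d+1})$ modulo affine terms, with $d\ge1$. Then $G\in R_x$ solves~\eqref{eq:lin}. By Lemma~\ref{lem:flows}, $G=\p_{\tilde f}F_0$ modulo affine terms. Replacing $f$ by $f+\hbar^d\tilde f$ increases $d$. Induction, starting from $f=0$, gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\emph{TR potentials are of finite type.} Let $F=F^{x,y}$. Condition (a) follows from (T4), and (b) from Proposition~\ref{prop:equiv}. By Lemma~\ref{lem:poles}, condition (c) follows once we show that $D(z)F_g\in\cM$ for $g\ge1$. We use induction on $g$ and write $D_j=D(z_j)$, $\Delta_j=\Delta(z_j)$.

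All $D(z)\p_a\p_bF_0$ lie in $\cM_1$, by (b) and~\eqref{eq:e}. Every $\p_a$ maps $\cM_m$ to $\cM_{m+2}$. So for $\gamma<g$ and $2\gamma-2+n>0$, some power of $Q(p_1)$ makes $D_1\cdots D_nF_\gamma$ polynomial in $p_1$. By symmetry,
\[
D_1\cdots D_nF_\gamma\in\cM^{\otimes n},
\]
with the tensor product over $R$. Divide~\eqref{eq:Fay} by its value at $\hbar=0$:
\[
e^{\Delta_1\Delta_2F-D_1D_2F_0}=1-\frac{(\Delta_1-\Delta_2)\p F-(D_1-D_2)\p F_0}{p_1-p_2}.
\]
The space $\cM$ is closed under products, and divided differences of its elements lie in $\cM^{\otimes2}$. Hence the coefficient of $\hbar^{2g}$ gives, for some $m$,
\begin{equation}\label{eq:rec}
D_1D_2F_g+\frac{W(p_1)-W(p_2)}{p_1-p_2}\in\cM_m\otimes\cM_m,\qquad W=D(z)\p F_g .
\end{equation}
Multiply by $I_i'(p_1)\,dp_1$ and sum the residues at $p_1=q_i$. The first term contributes zero, by (T2) and~\eqref{eq:moving}. The second contributes $-(I'W)_-(p_2)$, where $I'=(I_i')_i$. So $(I'W)_-\in\cM_m$. Then $Q^{m+1}W$ is regular at all $q_i$, which means that $W\in\cM_{m+1}$.

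Now~\eqref{eq:rec} shows that $\p_kD(z)F_g\in\cM_{m+1}$ for all $k$. By (T3),
\[
(1-2g)\,D(z)F_g=(E-\p_\Phi)D(z)F_g .
\]
The right side is a coefficientwise limit of $R$-linear combinations of the $\p_kD(z)F_g$, and $\cM_{m+1}$ is closed under such limits. This completes the induction.

\emph{KP solutions of finite type are TR potentials.} Proposition~\ref{prop:x} gives $x$ with $F_0\in R_x$, and allows us to take $v^k=\p\p_kF_0$. By (c), all $F_g$ lie in $R_x$. Proposition~\ref{prop:y} gives $y$ with $F_0=F_0^{x,y}$.

Let $g\ge1$, and suppose that $F_\gamma-F_\gamma^{x,y}$ is constant for $\gamma<g$. Then $G=F_g-F_g^{x,y}$ solves~\eqref{eq:lin}. By Lemma~\ref{lem:flows} and~\eqref{eq:h}, $\p G=h(f;v)+\mathrm{const}$ depends only on $v$. By (c) and the first part of the proof, $G$ depends on finitely many jets. If the highest of them had order $m\ge0$, then $\p G$ would depend on a jet of order $m+1$. The jets are independent by Lemma~\ref{lem:jets}, so $G$ is constant.

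\emph{Uniqueness.} By Lemma~\ref{lem:jets}, $F_0$ determines $\Xi$. This determines the points $q_i$ and the annihilator $\cO^x$, and hence each $x_i$ up to reparametrization. By (T3) and Lemma~\ref{lem:flows}, $F_0$ determines $\Phi$ modulo $\cO^x$.
\end{proof}

\section{Application: reductions of KP}\label{sec:red}

\begin{proof}[Proof of Theorem~\ref{th:red}]
\emph{Existence.} Let $U^0$ be a hydrodynamic reduction with symbol $\lambda(p,w)$. Let $T\subset\C((p^{-1}))/\C[p]$ be the $N$-dimensional span of the $\p_{w^\alpha}\lambda|_{w=0}$. Every element of $T$ equals $X|_{t=0}$ for a solution with linear data on the axis. For this solution $X_2|_{t=0}=(2pX)_-|_{t=0}$ also lies in $T$. So $T$ is a $\C[p]$-submodule. Being finite-dimensional, it lies in $\C(p)/\C[p]$ and is cyclic.

The solution $F_0$ that corresponds to a generator of $T$ satisfies (a) and (b) of Definition~\ref{def:finite}. By Propositions~\ref{prop:x} and~\ref{prop:equiv}, it solves $U^x|_{\hbar=0}$ for some $x$. Since~\eqref{eq:Jac} is invertible, $U^0=U^x|_{\hbar=0}$.

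\emph{Uniqueness.} Let $U_k=U^x_k+\hbar^d\delta U_k+O(\hbar^{d+1})$ be another reduction, with $d\ge1$. We show that $\delta U=0$. Solve both reductions with the data of $F_0$ on the axis. Modulo affine terms, the solutions differ by $\hbar^dG+O(\hbar^{d+1})$. Here $G\in R$ solves~\eqref{eq:lin}, and
\begin{equation}\label{eq:delta}
\p\p_kG=\delta U_k[v]+\sum_{\alpha\le N}\p_{v^\alpha}U_k^0(v)\cdot\p\p_\alpha G .
\end{equation}
We use the notation of Section~\ref{sec:jets}; we do not assume that $G\in R_x$.

Expand $a\in\C[[v]][p]$ as $a=\sum_ka_k(v)B_k'$ and put $\nabla_a=\sum_ka_k\p_k$. Since $\res B_k'\lambda^{-l}=k\delta_{kl}$, we have $\nabla_aH=\res\bigl(a\,D(z)H\bigr)$ for all $H\in R$, with the residue taken in $p$. By~\eqref{eq:e}, $\nabla_{Qc}$ kills all functions of $v$, for every polynomial $c$. Put
\[
G_2(a,b)=\sum a_kb_l\,\p_k\p_lG,\qquad G_3(a,b,c)=\sum a_kb_lc_m\,\p_k\p_l\p_mG .
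\]
Equation~\eqref{eq:lin} says that $G_2(a,b)=G_2(ab,1)$.

We have $\p_{v^\alpha}U^0_k=-\res B_k'Y_\alpha$, and $QY_\alpha$ is a polynomial. So~\eqref{eq:delta} gives
\begin{equation}\label{eq:nu}
\nu(b):=G_2(Qb,1)=\sum_k(Qb)_k\,\delta U_k[v].
\end{equation}
This is a differential polynomial of degree $d$ in $v$, and in particular it lies in $R_x$.

The expression $\nabla_{Qc}\,\nu(ab)=G_3(Qc,Qa,b)$ is symmetric in $a$ and $c$. Using this symmetry twice,
\[
\nabla_{Qc}\,\nu(b)=\nabla_Q\,\nu(bc)=\nabla_{Qbc}\,\nu(1).
\]
Put $W_b=D(z)\nu(b)$. As $c$ is arbitrary, $Q(W_b-bW_1)$ is a polynomial in $p$. Then $I_i'(W_b-bW_1)$ is regular at $q_i$, and~\eqref{eq:moving} for $\nu(b)$ gives $\Res_{q_i}b\,W_1I_i'\,dp=0$ for all polynomials $b$. So $I_i'W_1$ is regular at $q_i$ for every $i$. It follows that $W_1\in\cM_1$, and then that $W_b\in\cM_1$ for all $b$.

By Lemma~\ref{lem:poles}, $\nu(b)$ depends only on $v$. It has degree $d\ge1$ in the derivatives, so it is zero. The coefficient of $B'_{N+j+1}$ in $Qp^j$ is a nonzero constant. Hence~\eqref{eq:nu} with $b=1,p,p^2,\dots$ gives $\delta U_k[v]=0$ for all $k$. By Lemma~\ref{lem:jets}, $\delta U=0$.

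The last statement of the theorem now follows from Theorem~\ref{th:loop}.
\end{proof}

\begin{remark}\label{rem:FM}
In~\cite{FM}, an $N$-component reduction is a solution $u,\mu^1,\dots,\mu^N$ of the Gibbons--Tsarev system in Riemann invariants $\rho^1,\dots,\rho^N$. Take a point where the $\mu^i$ are distinct and all $\p_{\rho^i}u\ne0$. By Galilean invariance we may assume that $u=0$ there. The system is the compatibility condition of the equations
\[
\p_{\rho^i}\lambda=\frac{\p_{\rho^i}u}{p-\mu^i}\,\lambda' ,
\]
see~\cite{GT}. Solve them with $\lambda=p$ at the chosen point. The Jacobian of $(\res\lambda^k)_{k\le N}$ at this point is the invertible matrix $k(\mu^i)^{k-1}\p_{\rho^i}u$. We obtain a hydrodynamic reduction in our sense, with flows $\p_k\rho^i=B_k'(\mu^i)\,\p\rho^i$. The flows $\frac12\p_2$ and $\frac13\p_3$ of its deformation, with $u=u_1$, give the decomposition of the KP equation conjectured in~\cite{FM}. The choice of $u_1,\dots,u_N$ as dependent variables fixes the freedom of Miura transformations. Our uniqueness statement concerns reductions of the whole hierarchy.
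\end{remark}

\section{Application: cohomological field theories}\label{sec:CohFT}

\begin{proof}[Proof of Corollary~\ref{cor:CohFT}]
Let $\eta$ be the metric, $\star$ the product and $N=\dim V$. Write $\p_{\alpha,d}$ for the derivatives in $T$, and $\p_e$ for the derivative along the unit. Put $v^\alpha=\sum_\beta\eta^{\alpha\beta}\p_e\p_{\beta,0}\cF_0$. We use three standard facts, which do not require semisimplicity~\cite{DZ,Ge,BPS}:
\begin{itemize}
\item $\p_{\alpha,a}\p_{\beta,b}\cF_0$ is a power series in $v$, of order greater than $a+b$;
\item $\p_{\alpha,d}v=a_{\alpha,d}(v)\star\p_ev$, where $a_{\alpha,0}$ is the $\alpha$-th basis vector and $a_{\alpha,d}=O(v^d)$;
\item for $g\ge1$, $\cF_g$ is a function of $v,\p_ev,\dots,\p_e^{3g-2}v$.
\end{itemize}

Normalization changes the $A_k$ by a triangular transformation and removes the quadratic form. So assume that $F=\cF(\sum_kt_kA_k)$ is a KP solution. We have $\p_a\p_b\p_cF_0(0)=\eta(A_a(0)\star A_b(0),A_c(0))$. This has rank $N$, because the $A_k(0)$ span $V$ and the algebra has a unit. So (a) holds, and (b) follows from the first fact.

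The matrix~\eqref{eq:Jac} is invertible, so $A_1(0)$ is an invertible element of the algebra. By the second fact, $\p_kv=a_k(v)\star\p_ev$ with $a_k(0)=A_k(0)$. Thus $\p_ev=a_1(v)^{-1}\star\p v$. Iteration expresses the $\p_e$-jets of $v$ through its $\p$-jets of at most the same order. The third fact now gives (c), and Theorem~\ref{th:main} applies.

Finally, compare $\p_2v=a_2\star a_1^{-1}\star\p v$ with $X_2=(2pX)_-$. The variables $v$ and $\p v$ are independent. So multiplication by $a_2\star a_1^{-1}$ is conjugate to multiplication by $2p$ on $\C[[v]][p]/(Q)$. By the proof of Lemma~\ref{lem:poles}, the roots of $Q$ are generically distinct. An $N$-dimensional commutative algebra with a unit and an element with $N$ distinct eigenvalues is semisimple.
\end{proof}

\appendix

\section{Convergence of the coefficients}\label{sec:conv}

The deformations in~\cite{FM} are formal in $\hbar$, but their coefficients are functions of the fields. The following statement provides this.

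\begin{proposition}
If $U^0$ is a hydrodynamic reduction and the series $U^0_{N+1}$ converges, then all coefficients in $\C[[w]]$ of its deformation converge.
\end{proposition}

\begin{proof}
The monic polynomial $Q$ is determined by the equations $\res QY_\alpha=0$, and $Y_\alpha=(QY_\alpha)_+/Q$. These formulas involve only $U^0_1,\dots,U^0_{N+1}$, so $Q$ and the $Y_\alpha$ are analytic in $w$. With linear data on the axis, the series~\eqref{eq:defx} converge by the Cauchy--Kovalevskaya theorem.

Fix small circles around the $q_i$. The equations $\p_{w^\alpha}\lambda=-Y_\alpha\lambda'$ and $\lambda|_{w=0}=p$ show that, for small $w$, $\lambda-p$ is holomorphic and small on and outside these circles. So $I_i=x_i(\lambda)$ is holomorphic near the $i$-th circle, and $I_i'\ne0$ there.

Write the coefficient of $\hbar^d$ in $L$ as $\lambda'Z_d$, for $d\ge1$. Conditions~\eqref{eq:GD} take the form
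\[
(I'Z_d)_-=K_-,\qquad\res B_k'Z_d=c_k\quad(k\le N),
\]
where $K$ and $c_k$ are finite differential expressions in the $x_i^{(j)}(\lambda)$ and the earlier coefficients. Since $\res B_k'Y_\alpha=-\delta_{k\alpha}$ for $k\le N$, the solution is
\[
Z_d=(K/I')_-+\sum_{k\le N}\bigl(\res B_k'(K/I')_--c_k\bigr)Y_k .
\]
The projection $(\cdot)_-$ is a Cauchy integral over the fixed circles. By induction, the coefficients of every $Z_d$ are holomorphic in $w$.
\end{proof}

\end{document}
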